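\documentclass[10pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{main}{Theorem}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathbb P}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\pr}{\noindent\underline{\bf Proof:}\ }
\newcommand{\rek}{\noindent\underline{\bf Remark:}\ }

\begin{document}

\title{Secant defects and composition algebras:\\
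a Desargues theorem for smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}

Projective spaces over the associative composition algebras exist in every
dimension and have secant defect $1$, $2$ or $4$. Over the octonions there is
only a plane, of defect $8$. We show that this is a special case of a theorem on
all smooth complex projective varieties: if the planes spanned by three points of
$X\subset\p^N$ do not fill $\p^N$, then the secant defect of $X$ is at most $4$.
The bound is sharp. It answers the question of Lazarsfeld and Van de Ven on the
boundedness of secant defects when $N\geq 3\dim X-12$. For smooth $n$-folds in
$\p^{2n-4}$, it replaces Zak's quadratic bound on $h^0(\cO(1))$ by a linear one.

\medskip
\noindent
{\it AMS mathematical classification\/}: 14N07, 14N05, 14M07, 14F45.

\begin{center}
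{\bf Introduction}
\end{center}

Let $\cA$ be a complex composition algebra, of dimension $a\in\{1,2,4,8\}$.
In \cite{chaput}, Chaput studies the projective space $\p^k_\cA$, realized as the
variety of rank one elements in a Jordan algebra of Hermitian matrices of order
$k+1$. For $a=1,2,4$ and any $k$, this gives the Veronese variety $v_2(\p^k)$, the
Segre variety $\p^k\times\p^k$ and the Grassmannian $G(2,2k+2)$. For $a=8$ the
series stops at $k=2$, with the $16$-dimensional $E_6$-variety in $\p^{26}$.
Synthetic geometry explains this by the theorem of Desargues: a plane which lies
in a projective three-space has associative coordinates. Here we prove a theorem
of this kind for arbitrary smooth projective varieties, with no algebra given in
advance.

Both $a$ and the condition $k\geq3$ have a meaning for any irreducible
nondegenerate variety $X\subset\p^N$ of dimension $n$. Let $\sigma_j(X)$ be the
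closure of the union of the linear spaces spanned by $j$ points of $X$. The
{\it secant defect\/} of $X$ is
$$\delta=\delta(X)=2n+1-\dim\sigma_2(X).$$
For $X=\p^k_\cA$ with $k\geq2$ we have $\delta=a$, and $\sigma_3(X)\neq\p^N$
exactly when $k\geq3$.

\begin{main}
Let $X\subset\p^N$ be a smooth irreducible nondegenerate complex projective
variety such that $\sigma_3(X)\neq\p^N$. Then $\delta(X)\leq4$. If $\delta(X)=4$,
then $b_4(X)\geq2$.
\end{main}

The Grassmannians $G(2,k)$ with $k\geq8$ have $\delta=4$ and $\sigma_3\neq\p^N$.
The octonionic plane shows that $\sigma_3$ cannot be replaced by $\sigma_2$, and
cones show that smoothness is needed.

Lazarsfeld and Van de Ven \cite{lv} asked whether the secant defect of smooth
varieties with $\sigma_2(X)\neq\p^N$ is bounded; see also \cite{lm}. No example
with $\delta>8$ is known. Zak \cite[Ch.~V]{zak} proved that $\delta\leq n/j$ if
$\sigma_j(X)\neq\p^N$, and that for $\delta>0$
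\begin{equation}
N\ \leq\ \frac{n(n+\delta+2)+\epsilon(\delta-\epsilon-2)}{2\delta},
\label{zakbound}
\end{equation}
where $\epsilon$ is the remainder of $n$ modulo $\delta$. The composition
algebras appear in his classification of the varieties for which (\ref{zakbound})
is an equality, the Scorza varieties \cite[Ch.~VI]{zak}, \cite{scorza}. Later
classifications \cite{mss,cc,han} also concern extremal or nearly extremal cases.
For varieties whose entry loci are quadrics, Russo \cite{russo} showed that
$2^{[(\delta-1)/2]}$ divides $n-\delta$. The theorem above assumes neither
extremality nor anything on the entry loci, and it replaces $\delta\leq n/3$ by
an absolute bound. It has the following consequences, proved in section
\ref{consequences}.
\begin{itemize}
\item
If $\delta\geq5$ and $\sigma_2(X)\neq\p^N$, then $N\leq 3n+2-3\delta$. So the
question of Lazarsfeld and Van de Ven has a positive answer, with the sharp bound
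$4$, as soon as $N\geq3n-12$.
\item
A smooth nondegenerate $n$-fold $X\subset\p^r$ with $r\leq2n-4$ is linearly
normal or satisfies $h^0(\cO_X(1))\leq3(r-n)$. For $r=2n-3$ the Grassmannians
reach $h^0(\cO_X(1))=(n+2)(n+4)/8$.
\end{itemize}
We do not settle the question when $\sigma_3(X)=\p^N$.

The proof studies the locus $Y$ along which a general hyperplane tangent at three
points touches $X$. Such contact loci were used by Zak and studied systematically
by Chiantini and Ciliberto \cite{cc}. As in \cite{gh,landsberg}, second
fundamental forms turn the problem into one on linear spaces of matrices. The
points of $Y$ become symmetric matrices of rank $m$ and order $3m$, so that $Y$
looks like a projective plane with matrix coordinates. The images of these
matrices form a vector bundle $\cE$ with $\cE\simeq\cE^*(-1)$, as in Ein's work on
dual defective varieties \cite{ein}. We then show that exchanging the two ends of
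a secant line does not preserve $\ch_2(\cE)$. On the other hand, by a theorem of
Barth type, this exchange acts trivially on cohomology in degree less than
$\delta$. Barth's theorem itself cannot be applied, because $Y$ need not be compact and
its closure may be singular. What we use instead is that $Y$ contains complete entry loci.

Section \ref{background} collects the facts we need on secant lines and on
involutions. Section \ref{contact} constructs $Y$; its results are gathered in
proposition \ref{summary}. The bound $\delta\leq4$ is proved in section
\ref{topology}, and applied in section \ref{consequences}. Section
\ref{extremal} is about the defects $4$ and $8$.

\tableofcontents

\section{Background on secant varieties}
\label{background}

We work over $\C$, and cohomology has rational coefficients. We write
$\p^N=\p V$. For a smooth subvariety $X\subset\p V$, let
$\hat X\subset V\setminus\{0\}$ be the cone over $X$, and let $T_x\subset V$ be
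its tangent space over $x\in X$. When no confusion can arise, a point of $\p V$
and a vector representing it are denoted by the same letter.

\subsection{Pointed secant lines}

Let $Y\subset\p V$ be a smooth connected locally closed subvariety. A point of
the blow-up of $Y\times Y$ along the diagonal is a pair $(x,y)$ together with a
line, which is the secant line $\scal{x,y}$ if $x\neq y$ and a tangent line at
$x$ if $x=y$. Let $\overline P_Y$ be the $\p^1$-bundle over this blow-up whose
points $p=(x,y,z)$ consist of such a line and a point $z$ on it. It is smooth and
irreducible, of dimension $2\dim Y+1$. We shall use:
\begin{itemize}
\item the map $\pi:\overline P_Y\to\p V$, $p\mapsto z$;
\item the involution $\iota$ which exchanges $x$ and $y$;
\item its fixed locus $D=\{x=y\}$, a smooth irreducible divisor;
\item the open subset $P_Y=\{z\neq x,\ z\neq y\}$, on which the line is
$\scal{x,z}$.
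\end{itemize}
Let $h_x,h_y,\zeta$ be the pull-backs of the hyperplane class by $x,y,z$. The
variety $P_Y\setminus D$ is a $\C^*$-bundle over the complement of the diagonal
in $Y\times Y$, with Euler class $\pm(h_x-h_y)$.

If $X$ is smooth and projective, then $\pi(\overline P_X)=\sigma_2(X)$. Hence the
fibres of $\pi$ have dimension at least $\delta$ at each of their points. Their
images in $X$ are the entry loci.

\begin{lemm}
In the Picard group of $P_Y$ we have $h_x=h_y$. Denoting this class by $h$, we
have $[D]=h-\zeta$. If $Z\subset P_Y$ is a subvariety and $\pi|_Z$ factors
through a proper morphism $g:Z\to R$, then $h$ and $\cO(D)$ are $g$-ample.
\label{pic}
\end{lemm}
\pr
Let $\Lambda$ be the rank two bundle defined by the line. On $P_Y$ it is spanned
by $x$ and $z$, and also by $y$ and $z$. So $\det\Lambda^*=h_x+\zeta=h_y+\zeta$.
The section $x\wedge y$ of $\det\Lambda\otimes\cO(h_x+h_y)$ vanishes exactly on
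$D$, to order one. This gives the two equalities. The map
$(x,y,g):Z\to\p V\times\p V\times R$ is proper and injective, hence finite. So
$2h=h_x+h_y$ is $g$-ample, while $\zeta$ comes from $R$.
\qed

\subsection{Involutions with ample fixed locus}

The next lemma plays the part of Barth's theorem. It is the usual application of
Artin vanishing to an eigenspace of a ramified covering, in a relative setting.

\begin{lemm}
Let $g:A\to R$ be a surjective projective morphism, with $A$ smooth and
connected, and let $d=\dim A-\dim R$. Let $\iota$ be an involution of $A$ with
$g\circ\iota=g$, which fixes pointwise a $g$-ample effective divisor $D$. Then
$\iota$ acts trivially on $H^q(A)$ for $q<d$. A nonzero anti-invariant class in
$H^d(A)$ remains nonzero on a general fibre of $g$.
\label{involution}
\end{lemm}
\pr
The restriction $g'$ of $g$ to $A\setminus D$ is an affine morphism. The triangle
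$$Rg'_!\Q\to Rg_*\Q\to R(g|_D)_*\Q$$
is $\iota$-equivariant, and $\iota$ acts trivially on its third term. So the
anti-invariant summand $K$ of $Rg_*\Q$ is a summand of $Rg'_!\Q$. For an affine
morphism, the functor $Rg'_!$ is left exact for the perverse $t$-structure
\cite[4.1.2]{bbd}. Since $A$ is smooth, $K[\dim A]$ lies in ${}^pD^{\geq0}(R)$.

An object of ${}^pD^{\geq0}(R)$ has no cohomology sheaf in degree less than
$-\dim R$, and its cohomology sheaf of degree $-\dim R$ has no nonzero section
supported on a proper closed subvariety. Therefore $H^q(R,K)=0$ for $q<d$, and
$H^d(R,K)=H^0(R,{\mathcal H}^dK)$ injects into the stalk of ${\mathcal H}^dK$ at
a general point.
\qed

\section{Contact loci and symmetric matrices}
\label{contact}

In this section and the next, $X\subset\p V$ is smooth, irreducible and
nondegenerate, with $\sigma_3(X)\neq\p V$ and $\delta\geq1$. Projection from a
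linear space disjoint from $\sigma_3(X)$ is finite on $\sigma_3(X)$ and is an
isomorphism on $X$. It does not change the dimensions of $\sigma_2(X)$ and
$\sigma_3(X)$. So we may and do assume that $\sigma_3(X)$ is a hypersurface. Let
$S\subset V$ be the cone over it.

\subsection{The dual variety of $\sigma_3(X)$}

Let $B\subset\p V^*$ be the smooth locus of the dual variety of $\sigma_3(X)$.
Since $S$ is not a hyperplane, $\dim B>0$. For $\xi\in B$, let $L_\xi\subset V$
be the annihilator of the affine tangent space of $B$ at $\xi$, and set
$W_\xi=\xi^\bot/L_\xi$. Once a linear form representing $\xi$ is chosen, the
tangent space $T_\xi B$ is identified with $W_\xi^*$.

Let $\xi(t)$ be a local parametrization of $B$, lifted to $V^*$, and let
$u(t)\in L_{\xi(t)}$. Differentiating
$\scal{\xi,u}=\scal{\partial_j\xi,u}=0$ gives
$$\scal{\xi,\partial_iu}=0,\qquad
\scal{\partial_j\xi,\partial_iu}=-\scal{\partial_i\partial_j\xi,u}.$$
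Hence there is a linear map $C_\xi:L_\xi\to S^2W_\xi$ such that the symmetric map
$C_\xi(u):W_\xi^*\to W_\xi$ satisfies
\begin{equation}
C_\xi(u)\,\partial_i\xi=\partial_iu\mod L_\xi.
\label{focal}
\end{equation}
Up to sign, this is the second fundamental form of $B$.

Let $\cL\to B$ be the vector bundle with fibres $L_\xi$. By the biduality
theorem, the map $\rho:\cL\to V$, $(\xi,u)\mapsto u$, is birational onto $S$. By
(\ref{focal}), it is an immersion at $(\xi,u)$ if and only if $C_\xi(u)$ is
invertible, and then its differential has image $\xi^\bot$. Let $\cU\subset\cL$
be the open set of these points. By Zariski's main theorem, $\rho$ identifies
$\cU$ with an open subset of the normalization $S^\nu$ of $S$.

Let $\hat P$ be the $\C^*$-bundle over $\overline P_X$ obtained by choosing a
vector over $z$. The two sum maps
$$\hat X^3\to S,\ (x,y,w)\mapsto x+y+w,\qquad
\hat P\times\hat X\to S,\ (p,w)\mapsto z+w$$
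are dominant and have smooth irreducible sources, so they lift uniquely to
$S^\nu$. The two sources share the dense open set where $x$ and $y$ are not
proportional and $z=x+y$, and there the lifts agree. Let
$$\cT\subset\hat X^3,\qquad\cN\subset\hat P\times\hat X$$
be the preimages of $\cU$. On both we have a morphism $\gamma$ to $B$, whose
fibres we denote by $\cT_\xi$ and $\cN_\xi$. By uniqueness of the lifts, $\cT$
and $\gamma$ are invariant under permutations of $x,y,w$, and $\cN$ and $\gamma$
are invariant under $\iota$.

\begin{lemm}
Let $Z\subset\hat P\times\hat X$ be an irreducible subvariety which meets
$\cN_\xi$, and on which $z+w\in L_\xi$. Then every point of $Z$ where
$C_\xi(z+w)$ is invertible belongs to $\cN_\xi$.
\label{rigid}
\end{lemm}
\pr
These points form an irreducible open subset of $Z$, which has two morphisms to
$S^\nu$: the lift of the sum, and $(p,w)\mapsto(\xi,z+w)\in\cU$. They agree at a
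point of $\cN_\xi$, and they have the same composition with $S^\nu\to S$. Since
$\rho$ is locally injective on $\cU$, they agree on an analytic neighbourhood of
this point, hence everywhere.
\qed

\subsection{The rank of a point of contact}

If $T_t\subset\xi^\bot$, we denote by $\cE_t$ the image of $T_t$ in $W_\xi$.

\begin{lemm}
We have $\dim B=3m$ for some integer $m\geq1$, and the following hold.
\begin{enumerate}
\item
Consider any point of $\cT$ or $\cN$, with image $\xi\in B$, and let
$t\in\{x,y,w\}$. Then $t\in L_\xi$ and $T_t\subset\xi^\bot$. Both $\dim\cE_t$ and
the rank of $C_\xi(t)$ are at most $m$.
\item
At a point of $\cT$ where $\gamma$ is a submersion,
$W_\xi=\cE_x\oplus\cE_y\oplus\cE_w$. Each $\cE_t$ has dimension $m$ and is the
image of $C_\xi(t)$.
\end{enumerate}
\label{rank}
\end{lemm}
\pr
On $\cT$ the sum factors through $\rho|_\cU$, so $T_x,T_y,T_w\subset\xi^\bot$.
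Let $u=x+y+w$. By (\ref{focal}), the differential of $\gamma$ is
\begin{equation}
(\tau_1,\tau_2,\tau_3)\mapsto C_\xi(u)^{-1}(\tau_1+\tau_2+\tau_3\bmod L_\xi).
\label{dgamma}
\end{equation}
If $x$ moves while $y$ and $w$ stay fixed, then $\xi$ continues to vanish on
$T_y$ and $T_w$. So $C_\xi(u)^{-1}\cE_x$ annihilates $\cE_y+\cE_w$. Thus the
spaces $\cE_x,\cE_y,\cE_w$ are pairwise orthogonal for the nondegenerate form
$C_\xi(u)^{-1}$ on $W_\xi$.

Suppose that $\gamma$ is a submersion at $(x,y,w)$. By (\ref{dgamma}) the three
spaces span $W_\xi$, and being orthogonal they are in direct sum. At a general
point of $\cT$ they have the same dimension $m$, by symmetry. So $\dim B=3m$.
By semicontinuity they always have dimension at most $m$, hence exactly $m$ where
$\gamma$ is a submersion.

At such a point, choose a local section of $\gamma$. Differentiating
$\scal{\xi,x}=0$ along it and using $T_x\subset\xi^\bot$, we get $x\in L_\xi$.
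Then (\ref{focal}), applied to the first component of the section, shows that
$\im C_\xi(x)\subset\cE_x$. The same holds for $y$ and $w$. The sum of the three
matrices is invertible, so the inclusions are equalities. This proves (2). The
conditions in (1) are closed and hold on a dense subset, so they hold everywhere.
\qed

\medskip
On $\cN$ the matrix $C_\xi(z)$ therefore has rank at least $2m$, so that $z$ is
not proportional to $x$ or $y$. Likewise, on $\cT$ the vectors $x$ and $y$ are
not proportional. Thus $\cN$ lies over $P_X\times X$, and $\cT$ is the
complement in $\cN$ of the divisor $x=y$.

\subsection{Limits of secant lines}

From now on $\xi$ is a fixed general point of $B$, and we write $L,W,C$ for
$L_\xi,W_\xi,C_\xi$. Since $\cN$ is smooth, generic smoothness shows that
$\gamma$ is a submersion at every point of $\cN_\xi$. Let $\Gamma\subset X$ be the
set of points which occur in a triple of $\cT_\xi$. We give $X\cap\p L$ its scheme
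structure.

\begin{lemm}
The set $\Gamma$ is open in $X\cap\p L$, which is smooth of dimension $n-m$ along
$\Gamma$. For every $(p,w)\in\cN_\xi$, the points $x,y,w$ belong to $\Gamma$.
\label{limit}
\end{lemm}
The second assertion says that the rank of $C(x)$ does not drop when a secant
line becomes tangent. It fails for singular varieties, for instance for cones.

\medskip
\pr
The variety $\cT_\xi$ is smooth of dimension $3(n+1-m)$ and is contained in
$(\hat X\cap L)^3$. By lemma \ref{rank}, the Zariski tangent space of this scheme
at a point of $\cT_\xi$ has the same dimension. So the scheme is smooth there and
coincides locally with $\cT_\xi$. This proves the first assertion.

For the second, we may assume that $p=(x,x,z)\in D$. Note that $z\in T_x\cap L$,
because $z+w$ and $w$ lie in $L$. The involution $\iota$ acts as a reflection on
the tangent space of $\cN$ at $(p,w)$. Let $\nu$ be an eigenvector for the
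eigenvalue $-1$. As $\gamma\circ\iota=\gamma$, we have $d\gamma(\nu)=0$. So there
is a holomorphic arc in the smooth variety $\cN_\xi$ with tangent vector $\nu$.
It is transversal to $D$, so the punctured arc lies in $\cT_\xi$.

In local coordinates on $X$, the blow-up of $X\times X$ is parametrized by
$(t,v,s)\mapsto(t+sv,t-sv)$, where one coordinate of $v$ is equal to $1$. The
involution is $s\mapsto-s$, so $\nu$ projects to a nonzero multiple of
$\partial/\partial s$. Hence the $x$-component of our arc is an arc in
$\overline\Gamma$ through $x$, whose derivative is nonzero and directed along the
line $\scal{x,z}$. Therefore $z$ lies in the tangent cone at $x$ of the cone over
$\overline\Gamma$. This tangent cone has dimension $n+1-m$.

By lemma \ref{rigid}, the point $((x,x,z'),w)$ belongs to $\cN_\xi$ for every
$z'\in T_x\cap L$ close to $z$. So the tangent cone contains an open subset of
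$T_x\cap L$, and $\dim(T_x\cap L)\leq n+1-m$. Since $X\cap\p L$ contains
$\overline\Gamma$, it is smooth of dimension $n-m$ at $x$.

Let $Y'$ be the connected component of the smooth locus of $X\cap\p L$ containing
$x$. Then $p\in P_{Y'}$. By lemma \ref{rigid} again, $(p',w)\in\cN_\xi$ for all
$p'$ close to $p$ which lie over $P_{Y'}$. We can take $p'=(x,y',z')$ with
$y'\neq x$. So $x$ and $w$ occur in a triple of $\cT_\xi$.
\qed

\subsection{Summary of properties of the contact locus}

\begin{prop}
There are a subspace $L\subset V$, a vector space $W$ of dimension $3m>0$, a
linear map $C:L\to S^2W$, and a smooth connected open subscheme $Y$ of
$X\cap\p L$, with the following properties.
\begin{enumerate}
\item
For $x\in Y$, the matrix $C(x)$ has rank $m$. Let $\cE_x\subset W$ be its image.
\item
For $x\in Y$, there are $y,w\in Y$ such that $\cE_x\oplus\cE_y\oplus\cE_w=W$.
\item
Let $\Omega\subset P_Y\times Y$ be the open set of pairs $(p,w)$ such that
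$\im C(z)+\cE_w=W$. If $(p,w)\in\Omega$, and if $\Sigma$ is the connected
component through $p$ of the fibre of $\pi:\overline P_X\to\p V$, then
$\Sigma\times\{w\}\subset\Omega$.
\end{enumerate}
\label{summary}
\end{prop}
\pr
Let $(p,w)\in\cN_\xi$, and let $\Sigma$ be the connected component through $p$ of
the fibre of $\pi$. Lift $\Sigma$ to $\hat P$ by means of the constant vector
$z$. Lemma \ref{rigid}, applied to its irreducible components one after the
other, gives $\Sigma\times\{w\}\subset\cN_\xi$. So $\Sigma\subset P_X$, and by
lemma \ref{limit} the maps $x$ and $y$ send $\Sigma$ to $\Gamma$. Since
$\dim\Sigma\geq\delta\geq1$, lemma \ref{pic} shows that $\Sigma$ meets $D$. Thus
$x(\Sigma)$ and $y(\Sigma)$ lie in the same connected component of $\Gamma$. By
symmetry, the three points of a triple of $\cT_\xi$ lie in the same connected
component.

Let $Y$ be a connected component of $\Gamma$. Then (1) and (2) follow from lemma
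\ref{rank}. On $P_Y$ the rank of $C(z)$ is at most $2m$. As the matrices are
symmetric, $(p,w)$ lies in $\Omega$ if and only if $C(z+w)$ is invertible, for
any choice of vectors over $z$ and $w$. The preimage of $\Omega$ in
$\hat P\times\hat X$ is irreducible and meets $\cN_\xi$. By lemma \ref{rigid} it
is contained in $\cN_\xi$, so the previous paragraph applies to any
$(p,w)\in\Omega$. For $(x',y',z)\in\Sigma$, the points $x',y'$ are then in $Y$
and the line $\scal{x',z}$ is in $\p L$. If $x'=y'$, this line is tangent to
$X\cap\p L$, hence to $Y$. So $\Sigma\subset P_Y$, and (3) follows.
\qed

\section{Topology of the contact locus}
\label{topology}

We keep the notation of proposition \ref{summary}. The spaces $\cE_x$ form a
vector bundle $\cE$ on $Y$. For a class $\lambda\in H^*(Y)$, we write
$\lambda_x,\lambda_y,\lambda_w$ for its pull-backs to $P_Y\times Y$, and
$\lambda_1,\lambda_2,\ldots$ for its pull-backs to a power of $Y$. The hyperplane
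class of $Y$ is also denoted by $h$.

\subsection{The family of entry loci}

Let $P^\circ\subset P_Y$ be the projection of $\Omega$. It is open, nonempty and
stable under $\iota$. Let $\tilde\pi:\overline P_X\to\tilde S$ be the Stein
factorization of $\pi$. By proposition \ref{summary}(3), $P^\circ$ is a union of
fibres of $\tilde\pi$. If $Z$ is its closure in $\overline P_X$, then
$R=\tilde\pi(P^\circ)$ is the complement of $\tilde\pi(Z\setminus P^\circ)$ in
$\tilde\pi(Z)$. So $R$ is a variety, and we obtain a surjective projective
morphism with connected fibres
$$g:P^\circ\to R,\qquad d:=\dim P^\circ-\dim R\geq\delta.$$
By lemma \ref{pic}, $h$ and $D$ are $g$-ample. Every fibre meets $D$, so it is
stable under $\iota$. Thus lemma \ref{involution} applies to $g$.

From now on $\Sigma$ is a general fibre of $g$. It is smooth and irreducible of
dimension $d$. On $\Sigma$ the class $\zeta$ vanishes and $h$ is ample. In
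particular the map $x:\Sigma\to Y$ is finite, so $\dim Y\geq d$ and $h\neq0$ in
$H^2(Y)$. We choose $w_0\in Y$ such that $\Sigma\times\{w_0\}\subset\Omega$.

On $P^\circ$ the matrix $C(z)$ has rank exactly $2m$, and its images form a
vector bundle $\cF$. Outside $D$ we have $\cF=\cE_x\oplus\cE_y$. By continuity,
$\cE_x$ and $\cE_y$ are subbundles of $\cF$ on the whole of $P^\circ$.

\subsection{Degenerate triangles}

Let $\Delta\subset Y^3$ be the divisor of triples such that
$\cE_x+\cE_y+\cE_w\neq W$. It is stable under permutations. Let $M\subset Y^2$ be
the projection of $Y^3\setminus\Delta$. Then $P^\circ\setminus D$ is the
$\C^*$-bundle over $M$ with Euler class $\pm(h_1-h_2)$. For $(p,w)\in\Omega$, the
pairs $(x,w)$ and $(w,x)$ belong to $M$. This is clear if $p\notin D$, and
otherwise we move $p$ off $D$, keeping $x$ fixed.

\begin{lemm}
Each irreducible component of $\Delta$ is stable under all permutations of the
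three factors. The complement of $M$ in $Y^2$ has codimension at least two.
\label{symmetric}
\end{lemm}
\pr
Let $G$ be a component. Say that $G$ involves the $i$-th variable if it dominates
$Y^2$ under the projection which forgets this variable. Otherwise $G$ is the
preimage of a divisor under that projection.

Suppose that $G$ involves the third variable, and let $(x,y,w)\in G$ be general.
It lies on no other component of $\Delta$. The pair $(x,y)$ is general, so some
point $(x,y,z)$ lies on an irreducible fibre $\Sigma'$ of $g$. For every
$(x',y',z)\in\Sigma'$ we have
$$\cE_{x'}+\cE_{y'}\subset\im C(z)=\cE_x+\cE_y,$$
so $(x',y',w)\in\Delta$. These triples form an irreducible family through
$(x,y,w)$, so they all lie in $G$. Since $\Sigma'$ is stable under $\iota$, we get
$(y,x,w)\in G$. Hence, if $G$ involves a variable, it is stable under the exchange
of the other two.

By proposition \ref{summary}(2), $G$ involves at least two variables, say the
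first two. It is then stable under the transpositions $(23)$ and $(13)$, hence
under all permutations. In particular it involves the third variable. So $\Delta$
contains no divisor of the form $G'\times Y$, which is the second assertion.
\qed

\begin{lemm}
Suppose that $\delta\geq3$. Then $H^1(Y)=0$, $H^2(Y)=\Q h$ and
$H^2(M)=\Q h_1\oplus\Q h_2$.
\label{low}
\end{lemm}
\pr
By lemma \ref{symmetric}, $H^q(M)=H^q(Y^2)$ for $q\leq2$. Let $\lambda\in H^q(Y)$
with $q=1$ or $2$. The class $\lambda_x-\lambda_y$ is anti-invariant, so it
vanishes on $P^\circ$ by lemma \ref{involution}. The Gysin sequence of
$P^\circ\setminus D\to M$ gives
$\lambda_1-\lambda_2\in(h_1-h_2)H^{q-2}(M)$. The K\"unneth formula now gives all
three statements.
\qed

\begin{lemm}
Suppose that $\delta\geq3$. Then $\zeta\neq0$ in $H^2(\Omega)$.
\label{zeta}
\end{lemm}
\pr
The kernel of $H^2(P_Y\times Y)\to H^2(\Omega)$ is spanned by the classes of the
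irreducible divisors disjoint from $\Omega$. The divisor $D\times Y$ meets
$\Omega$. Outside it, the complement of $\Omega$ is the preimage of $\Delta$, and
the map to $Y^3$ is a $\C^*$-bundle over an open subset. So the divisors in
question are the strict transforms $\tilde G$ of the components $G$ of $\Delta$.

By lemmas \ref{symmetric} and \ref{low}, $[G]=a(h_1+h_2+h_3)$ for some $a\in\Q$.
The pull-back of $G$ is $\tilde G+k(D\times Y)$ for some integer $k$. By lemma
\ref{pic},
$$[\tilde G]=a(2h+h_w)-k(h-\zeta).$$
This class vanishes on $\Sigma\times\{w_0\}$, so $k=2a$ and
$[\tilde G]=a(2\zeta+h_w)$.

It remains to see that $\zeta$ is not a multiple of $2\zeta+h_w$ in
$H^2(P_Y\times Y)$. Restricting to $\{p\}\times Y$, we see that the coefficient
would be zero. But $\zeta\neq0$: as $\dim Y\geq2$, the embedded tangent space of
$Y$ at a point $x$ contains a line $\ell$ which misses $x$, and $\zeta$ has degree
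one on the curve $\{(x,x,z):z\in\ell\}\subset P_Y$.
\qed

\subsection{The second Chern character}

The map $C$ induces an isomorphism $\cE^*(-1)\simeq\cE$ on $Y$. Therefore
$c_1(\cE)=-mh/2$. We set
$$\alpha=\frac2m\,\ch_2(\cE)\in H^4(Y).$$

\begin{lemm}
In $H^4(\Omega)$ we have
\begin{equation}
\alpha_x+\alpha_y+\alpha_w=\zeta(h-\zeta).
\label{triangle}
\end{equation}
\end{lemm}
\pr
On $P^\circ$, the matrix $C(z)$ gives an isomorphism
$\cF^*\otimes\cO(-\zeta)\simeq\cF$. Outside $D$, choose vectors with $z=x+y$. A
linear form which vanishes on $\cE_y$ is in the kernel of the symmetric matrix
$C(y)$, so $C(z)$ sends it into $\cE_x$. By continuity and for reasons of rank,
our isomorphism maps $(\cF/\cE_y)^*\otimes\cO(-\zeta)$ onto $\cE_x$ everywhere.
Passing to the quotients,
$$\cF/\cE_x\simeq\cE_y^*\otimes\cO(-\zeta)\simeq\cE_y\otimes\cO(h-\zeta).$$
Using $c_1(\cE_y)=-mh/2$, we obtain
$$\frac2m\,\ch_2(\cF)=\alpha_x+\alpha_y-h(h-\zeta)+(h-\zeta)^2
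=\alpha_x+\alpha_y-\zeta(h-\zeta).$$
On $\Omega$, the bundle $\cF\oplus\cE_w$ is trivial.
\qed

\begin{prop}
Suppose that $\delta\geq3$. Then $\alpha_x\neq\alpha_y$ in $H^4(P^\circ)$.
\label{key}
\end{prop}
\pr
Assume that $\alpha_x=\alpha_y$. Restricting (\ref{triangle}) to
$\Sigma\times\{w_0\}$, we find that $\alpha_x=0$ on $\Sigma$. By the Gysin
sequence and lemma \ref{low}, there are $a,b\in\Q$ such that
$$\alpha_1-\alpha_2=(h_1-h_2)(ah_1+bh_2)\quad\text{in }H^4(M).$$
Pull this back by the two maps $\Sigma\to M$ given by $p\mapsto(x,w_0)$ and
$p\mapsto(w_0,x)$. We get $ah^2=bh^2=0$ on $\Sigma$, so $a=b=0$. Thus
$\alpha_1=\alpha_2$ on $M$. Pulling back by $(x,w):\Omega\to M$ gives
$\alpha_x=\alpha_w$ on $\Omega$, and (\ref{triangle}) becomes
\begin{equation}
\zeta h=\zeta^2+3\alpha_w\quad\text{in }H^4(\Omega).
\label{final}
\end{equation}

The right hand side comes from $R\times Y$, whereas $h$ is ample on the fibres of
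$g$. We want to integrate along these fibres. Since $R$ may be singular, we first
change the base. Let $R_0\subset R$ be a dense open set over which $g$ is smooth,
and let $P_0=g^{-1}(R_0)$. Let $A$ be a projective resolution of the closure of
$P_0\times_{R_0}P_0$ in $P^\circ\times_RP^\circ$, and let
$q_1,q_2:A\to P^\circ$ be the two projections. Set
$$A'=\{(c,w)\in A\times Y:\ (q_1(c),w)\in\Omega\}.$$
By proposition \ref{summary}(3), both $q_1$ and $q_2$ induce maps $A'\to\Omega$,
which we denote by the same letters. The first is a proper morphism of smooth
varieties, of relative dimension $d$. The classes $\zeta$ and $\alpha_w$ have the
same pull-backs under $q_1$ and $q_2$. So if we pull back (\ref{final}) by $q_2$
and multiply by $q_2^*h^{d-1}$, we get
$$q_1^*\zeta\cdot q_2^*h^d=q_1^*(\zeta^2+3\alpha_w)\cdot q_2^*h^{d-1}.$$
Now apply the Gysin map $q_{1*}$. The class $q_{1*}q_2^*h^{d-1}$ has negative
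degree, so it is zero. The class $q_{1*}q_2^*h^d$ is the positive number
$\int_\Sigma h^d$. By the projection formula, $\zeta=0$ in $H^2(\Omega)$. This
contradicts lemma \ref{zeta}.
\qed

\begin{theo}
Let $X\subset\p^N$ be a smooth irreducible nondegenerate variety such that
$\sigma_3(X)\neq\p^N$. Then $\delta(X)\leq4$.
\label{desargues}
\end{theo}
\pr
We may assume that $\delta\geq3$. By proposition \ref{key}, $\alpha_x-\alpha_y$
is a nonzero anti-invariant class in $H^4(P^\circ)$. By lemma \ref{involution},
$d\leq4$, and we know that $\delta\leq d$.
\qed

\section{Varieties of small codimension}
\label{consequences}

We use one more known result, the superadditivity theorem of Zak
\cite[Ch.~V, Theorem 1.8]{zak} (see \cite[\S3.1]{mss} for another proof). If
$X\subset\p^N$ is smooth, irreducible and nondegenerate of dimension $n$, and if
$\sigma_2(X)\neq\p^N$, then
\begin{equation}
\dim\sigma_3(X)\leq3n+2-3\delta.
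\label{super}
\end{equation}

\begin{coro}
Let $X\subset\p^N$ be smooth, irreducible and nondegenerate of dimension $n$,
with $\sigma_2(X)\neq\p^N$. If $\delta\geq5$, then $N\leq3n+2-3\delta$. In
particular, $\delta\leq4$ whenever $N\geq3n-12$.
\label{linear}
\end{coro}
\pr
By theorem \ref{desargues}, $\sigma_3(X)=\p^N$. Apply (\ref{super}).
\qed

\medskip
So the quadratic growth in Zak's bound (\ref{zakbound}), which does occur for
$\delta=1,2,4$, occurs for no defect greater than $4$.

\begin{coro}
Let $X\subset\p^r$ be smooth, irreducible and nondegenerate of dimension $n$,
with $r\leq2n-4$. If $X$ is not linearly normal, then
$$h^0(X,\cO_X(1))\leq3(r-n).$$
\label{sections}
\end{coro}
\pr
Let $X'\subset\p^N$ be the embedding by the complete linear system, so that
$N>r$. Since $X'$ projects isomorphically onto $X$, the centre of projection
misses $\sigma_2(X')$. Hence $\dim\sigma_2(X')\leq r$ and
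$\delta(X')\geq2n+1-r\geq5$. By corollary \ref{linear},
$N+1\leq3(n+1-\delta(X'))\leq3(r-n)$.
\qed

\medskip
\rek
Equality holds for the projection of the octonionic plane to $\p^{25}$. The
hypothesis on $r$ cannot be weakened. Indeed $G(2,k)$ has dimension $n=2k-4$ and
projects isomorphically to $\p^{2n-3}$, with $h^0(\cO(1))=(n+2)(n+4)/8$. This
exceeds $3(n-3)$ for $k\geq8$.

\begin{coro}
Let $X\subset\p^N$ be any irreducible nondegenerate variety such that
$\sigma_3(X)\neq\p^N$. Then $\delta(X)\leq5+\dim\operatorname{Sing}X$, where
$\dim\emptyset=-1$.
\label{singular}
\end{coro}
\pr
Let $b=\dim\operatorname{Sing}X$, and suppose that $\delta\geq b+6$. Note that
$n\geq\delta$, because $\dim\sigma_2(X)>n$. Let $\Lambda$ be a general linear
space of codimension $b+1$. Then $X'=X\cap\Lambda$ is smooth, irreducible and
nondegenerate in $\Lambda$, and $\sigma_j(X')\subset\sigma_j(X)\cap\Lambda$. So
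$\sigma_3(X')\neq\Lambda$ and $\delta(X')\geq\delta-b-1\geq5$, contrary to
theorem \ref{desargues}.
\qed

\medskip
This is sharp for every $b$: take the cone with vertex $\p^b$ over $G(2,k)$, with
$k\geq8$.

\section{The quaternionic and octonionic cases}
\label{extremal}

It is instructive to follow the proof for the quaternionic three-space
$X=G(2,8)$. Here $\sigma_3(X)$ is the Pfaffian quartic, $L=\Lambda^2\C^6$,
$Y=G(2,6)$ and $m=4$. The bundle $\cE$ is the sum of two copies of the
tautological subbundle. The fibre $\Sigma$ is the quadric $G(2,4)$, and
$\alpha_x-\alpha_y$ restricts to the difference of its two families of planes.
Such a class exists on every variety of maximal defect, and this gives the last
assertion of the theorem in the introduction.

\begin{prop}
Let $X\subset\p^N$ be a smooth irreducible nondegenerate variety with
$\sigma_3(X)\neq\p^N$ and $\delta=4$. Then $b_4(X)\geq2$.
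\end{prop}
\pr
We use the notation of sections \ref{contact} and \ref{topology}. The proof of
theorem \ref{desargues} gives $d=4$. By lemma \ref{involution} and proposition
\ref{key}, $\alpha_x\neq\alpha_y$ on $\Sigma$.

On $\cN$, consider the map of vector bundles $T_x\to V/L_{\gamma(p,w)}$. By
lemmas \ref{rank} and \ref{limit}, it has rank at most $m$ everywhere and rank
$m$ along $\cN_\xi$. Its image is therefore a vector bundle on a Zariski
neighbourhood of $\cN_\xi$, and on $\Sigma\times\{w_0\}$ this bundle is $\cE_x$.
Restrict it to $\hat P\times\{w_0\}$, and extend it to a coherent sheaf on
$\hat P$. The Chern character of this sheaf is algebraic, so it comes from
$\overline P_X$. Hence $\alpha_x|_\Sigma$ is the restriction of a class in
$H^4(\overline P_X)$. Since $\zeta=0$ on $\Sigma$, we may take this class to come
from the blow-up of $X\times X$. The classes supported on the exceptional divisor
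are invariant under $\iota$. So $(\alpha_x-\alpha_y)|_\Sigma$ is the restriction
of an anti-invariant class in $H^4(X\times X)$.

Barth's theorem \cite{barth} states that $H^q(\p^r)\to H^q(X)$ is an isomorphism
for $q\leq2n-r$ when $X\subset\p^r$ is smooth. Our $X$ embeds in $\p^{2n-3}$ by
projection, so $H^1(X)=0$ and $H^2(X)=\Q h$. If $b_4(X)$ were equal to $1$, the
anti-invariant part of $H^4(X\times X)$ would be spanned by $h_1^2-h_2^2$. This
class vanishes on $\Sigma$, a contradiction.
\qed

\medskip
We do not know whether the Grassmannians of lines and their isomorphic
projections are the only varieties which satisfy these hypotheses.

Finally, an octonionic projective space of dimension at least three should have
$\delta=8$ and $\sigma_3\neq\p^N$. By theorem \ref{desargues}, no smooth variety
has these two properties, whatever its dimension or its automorphism group. By
corollary \ref{singular}, any variety which has them is singular along a locus of
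dimension at least three.

\end{document}
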